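\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\roman*)$}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Qalg}{\overline{\Q}}
\newcommand{\sm}{\mathfrak{j}}
\newcommand{\fsm}{\mathfrak{f}}
\newcommand{\nh}{\operatorname{h}_{\operatorname{W}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

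\title[Singular moduli that are $S$-units]{An elementary proof that only finitely many singular moduli are $S$-units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Herrero, Menares and Rivera-Letelier proved that, given a singular modulus~$\sm_0$ and a finite set of primes~$S$, the difference $\sm-\sm_0$ is an $S$-unit for only finitely many singular moduli~$\sm$.
We give a short proof, which is moreover effective.
Equidistribution and deformation theory are replaced by a count of quaternions that rests on the divisor bound, and the required lower bound for the height is derived from Chebyshev's estimate.
We also recover the extension to modular functions for genus zero groups.
\end{abstract}

\maketitle

\section{Introduction}

The $j$-invariants of elliptic curves having complex multiplication are known as \emph{singular moduli}.
They are algebraic integers, and since the work of Gross and Zagier~\cite{GZ85} much attention has been paid to the primes dividing their differences.
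Habegger showed that only finitely many singular moduli are units~\cite{Hab15}, Bilu, Habegger and K\"uhne that none is~\cite{BHK20}, and Li that no difference of two of them is~\cite{Li21}.

Given a set of primes~$S$, call an algebraic number an \emph{$S$-integer} if it is integral over $\Z[1/p : p\in S]$, and an \emph{$S$-unit} if it is invertible in the ring of $S$-integers.
Thus an algebraic integer is an $S$-unit precisely when no prime outside~$S$ divides its norm.
The purpose of this paper is to give an elementary proof of the following result.
Its first assertion is the Main Theorem of Herrero, Menares and Rivera-Letelier in~\cite{HMR24}.

\begin{maintheorem}
Fix a singular modulus~$\sm_0$ and a finite set of primes~$S$.
Then $\sm-\sm_0$ is an $S$-unit for only finitely many singular moduli~$\sm$.
Moreover, their discriminants can be bounded effectively in terms of~$\sm_0$ and~$S$.
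\end{maintheorem}

As in~\cite{Hab15,HMR24}, we argue that if $\sm-\sm_0$ is an $S$-unit, then its height comes entirely from conjugates that are small at one of finitely many places, and that these contribute too little.
In~\cite{HMR24} this is done by bounding the proportion of conjugates of~$\sm$ in a disc of \emph{fixed} radius, which calls for complex and $p$-adic equidistribution theorems.
But the height of a singular modulus of discriminant~$D$ is at least of order $\log|D|$, so it is enough to treat discs whose radius is an arbitrarily small negative power of~$|D|$.
At that scale a factor~$|D|^{\varepsilon}$ can be lost, and the divisor bound suffices.

\subsection{Singular moduli in small discs}
Let $\Qalg$ be the algebraic closure of~$\Q$ in~$\C$, and let~$M_\Q$ consist of the primes and~$\infty$.
Write $|\cdot|_\infty$ for the complex absolute value.
For each prime~$p$ fix an embedding of~$\Qalg$ in~$\Qalg_p$, and write $|\cdot|_p$ for the absolute value with $|p|_p=1/p$.

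By a \emph{discriminant} we mean that of an imaginary quadratic order.
Let~$\Lambda_D$ be the set of $j$-invariants of elliptic curves whose endomorphism ring has discriminant~$D$, and put $h(D)\coloneqq\#\Lambda_D$.
The set~$\Lambda_D$ is a single Galois orbit of algebraic integers.
For~$\tau$ in the upper half-plane~$\HH$, the number~$j(\tau)$ is in~$\Lambda_D$ if and only if $a\tau^2+b\tau+c=0$ for some coprime integers $a>0$, $b$, $c$ with $b^2-4ac=D$.
We call such a triple $(a,b,c)$ a \emph{form of discriminant~$D$}.
For these facts see \cite[\S\S7, 10, 11 and~13]{Cox13}.

\begin{theoalph}
\label{t:discs}
Let~$\sm_0$ be in~$\Lambda_{D_0}$, let~$v$ be in~$M_\Q$ and let $\varepsilon>0$.
There are effective constants $C>0$ and $r_0>0$ such that, for every discriminant $D\neq D_0$ and every~$r$ with $0<r\le r_0$,
\[
\#\{\sm\in\Lambda_D : |\sm-\sm_0|_v\le r\}\le C\,r^{1/24}\,|D|^{1/2+\varepsilon}.
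\]
\end{theoalph}

When~$r$ is below a suitable power of~$1/|D|$, the right side is less than one and the disc contains no point of~$\Lambda_D$.
For this reason no separate Diophantine approximation result is needed.

\subsection{The height of a singular modulus}
If~$\alpha$ lies in a finite Galois extension of~$\Q$ with group~$G$, its \emph{Weil height} is
\begin{equation}
\label{eq:height}
\nh(\alpha)=\frac1{\#G}\sum_{\sigma\in G}\ \sum_{v\in M_\Q}\log^+|\sigma(\alpha)|_v,
\end{equation}
where $\log^+x\coloneqq\log\max\{1,x\}$.
We have $\nh(\alpha+\beta)\le\nh(\alpha)+\nh(\beta)+\log2$, and the product formula gives $\nh(1/\alpha)=\nh(\alpha)$ for $\alpha\ne0$.
Write~$H_D$ for the common height of the elements of~$\Lambda_D$.

\begin{theoalph}
\label{t:height}
There is an effective absolute constant~$C'$ such that every discriminant~$D$ satisfies
\[
\log|D|+\frac{|D|^{1/2}}{h(D)}\le C'(H_D+1).
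\]
\end{theoalph}

This inequality is known, see \cite[Lemma~3]{Hab15} and \cite[Section~4]{BHK20}.
There, the term $\log|D|$ is obtained from results of Colmez and of Nakkajima and Taguchi on Faltings heights.
The proof given here only counts forms.

\subsection{Genus zero groups}
Let~$\Gamma$ be a subgroup of $\SL(2,\R)$ commensurable to $\SL(2,\Z)$, and let~$X(\Gamma)$ be the compactification of $\Gamma\backslash\HH$.
We regard a meromorphic function~$f$ on~$X(\Gamma)$ also as a function on~$\HH$.
Its finite values at imaginary quadratic points are the \emph{singular moduli of~$f$}.
With little extra work, Theorems~\ref{t:discs} and~\ref{t:height} also give \cite[Theorem~A]{HMR24}, which reads as follows.

\begin{theoalph}
\label{t:genus0}
Suppose that~$X(\Gamma)$ has genus zero, and that~$f$ is nonconstant and algebraic over~$\Qalg(j)$.
Fix a singular modulus~$\fsm_0$ of~$f$ and a finite set of primes~$S$.
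Then $\fsm-\fsm_0$ is an $S$-unit for only finitely many singular moduli~$\fsm$ of~$f$.
\end{theoalph}

\subsection{Notes and references}
The proof in~\cite{HMR24} is ineffective.
It uses the equidistribution theorem of Duke and Clozel--Ullmo, the description of the $p$-adic limit measures of CM points in~\cite{HMR20,HMR21}, the deformation theory of formal modules, canonical subgroups, Siegel's class number bound and Colmez' height bound.
None of these is used here.
On the other hand, Theorem~\ref{t:discs} does not imply the statement about discs of fixed radius in \cite[Theorem~B]{HMR24}; we show that the Main Theorem does not need it.
Campagna~\cite{Cam23} obtained effective versions of the Main Theorem for special sets~$S$, assuming the generalized Riemann hypothesis when $\sm_0=0$.
We know of no earlier effective version for arbitrary~$S$.

The work closest in method to ours is~\cite{BHK20}, which treats $\sm_0=0$ and $S=\emptyset$.
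From it we take the idea of counting in discs that shrink with~$|D|$, and that of using both terms of Theorem~\ref{t:height} to avoid Siegel's bound.
Estimates like the case $v=\infty$ of Theorem~\ref{t:discs} are proved there and, for other~$\sm_0$, by Cai~\cite{Cai20}.

Sorting pairs of CM points by the trace of a product of two quaternions is the idea behind the formula of Gross and Zagier~\cite{GZ85}, extended by Lauter and Viray~\cite{LV15}.
Lemma~\ref{l:models} is a crude form of \cite[Proposition~2.3]{GZ85}, and Lemma~\ref{l:saturation}$(ii)$ is a variant of the optimality of embeddings in \cite[Proposition~2.2]{LV15}.
Commutators are used to bound $|\sm-\sm_0|_p$ from below in \cite[Proposition~4.1]{HMR24}, whose proof credits an idea of Charles~\cite{Cha18}.
The proof of Theorem~\ref{t:height} applies a classical device for multiplicative functions \cite[Theorem~01]{HT88} to a sum over reduced forms that was studied by Granville and Stark~\cite{GS00}.

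Our contribution is this proof of Theorem~\ref{t:height}, and the $p$-adic case of Theorem~\ref{t:discs}.
The latter is proved by one argument for all reduction types and all conductors.

\subsection{Organization}
Theorem~\ref{t:discs} is proved in Section~\ref{s:discs} and Theorem~\ref{t:height} in Section~\ref{s:height}.
These sections are independent of each other.
In Section~\ref{s:main} we deduce the Main Theorem, and then Theorem~\ref{t:genus0}.
Up to the end of Section~\ref{ss:main}, all implied constants and all thresholds for~$|D|$ are effective.

\section{Counting singular moduli in a disc}
\label{s:discs}

This section contains the proof of Theorem~\ref{t:discs}.
At each place we attach to a singular modulus near~$\sm_0$ a square root~$\phi$ of~$D$ in a quaternion order, and to~$\phi$ an integer~$t(\phi)$.
We show in Section~\ref{ss:quaternions} that~$t(\phi)$ nearly determines~$\phi$, and in Sections~\ref{ss:complex} and~\ref{ss:padic} that it takes few values.

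We keep the notation of Theorem~\ref{t:discs} and put
\[
T\coloneqq2(DD_0)^{1/2},
\qquad
\Lambda\coloneqq\{\sm\in\Lambda_D : |\sm-\sm_0|_v\le r\}.
\]
We assume, as we may, that~$\Lambda$ is nonempty.
Implied constants depend only on~$\sm_0$, $v$ and~$\varepsilon$.
It suffices to show that $\#\Lambda\ll r^{1/24}T^{1+\varepsilon}$.

\subsection{Square roots in a quaternion order}
\label{ss:quaternions}

\begin{lemma}
\label{l:quaternions}
Let~$R$ be an order in a quaternion algebra~$B$ over~$\Q$, possibly split, and let~$\phi_0$ in~$R$ satisfy $\phi_0^2=D_0$.
Let~$W$ be a set of elements~$\phi$ of~$R$ that satisfy $\phi^2=D$ and do not commute with~$\phi_0$.
Put $t(\phi)\coloneqq\phi\phi_0+\phi_0\phi$.
\begin{enumerate}
\item For every~$\phi$ in~$W$ we have $t(\phi)\in\Z$.
If~$B$ is definite, then $|t(\phi)|<T$.
\item If $|t(\phi)|\le2T$ for every~$\phi$ in~$W$, then $\#W\ll T^{\varepsilon}\cdot\#t(W)$.
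\end{enumerate}
\end{lemma}

\begin{proof}
Let~$\phi$ be in~$W$ and put $t\coloneqq t(\phi)$.
Both~$\phi$ and~$\phi_0$ have reduced trace zero, so the conjugate of~$\phi\phi_0$ is~$\phi_0\phi$.
Hence~$\phi\phi_0$ has reduced trace~$t$ and reduced norm~$DD_0$.
In particular, $t$ is an integer.
The element
\[
\psi\coloneqq\phi\phi_0-\phi_0\phi=2\phi\phi_0-t
\]
is nonzero, anticommutes with~$\phi_0$, and has reduced trace zero and reduced norm $m\coloneqq T^2-t^2$.
If~$B$ is definite then $m>0$, which proves~$(i)$.

In any case $m\neq0$.
Indeed, with $K\coloneqq\Q(\phi_0)$ we have $B=K\oplus K\psi$ and $K\psi=\psi K$.
If $\psi^2=-m$ were zero, then~$K\psi$ would be a nonzero proper ideal of the simple algebra~$B$.

Now let~$\phi'$ in~$W$ satisfy $t(\phi')=t$, and put $\psi'\coloneqq2\phi'\phi_0-t$.
The element~$\psi'\psi$ of~$R$ commutes with~$\phi_0$, so it is an integer of the imaginary quadratic field~$K$.
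It has norm~$m^2$, and it determines~$\phi'$ because~$\psi$ and~$\phi_0$ are invertible in~$B$.
The ring of integers of~$K$ has at most six units, and its number of ideals of norm~$m^2$ is at most the number of divisors of~$m^2$.
In the situation of~$(ii)$ we have $0<|m|\le3T^2$, so the divisor bound leaves $O(T^\varepsilon)$ possibilities for~$\phi'$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:discs} at the infinite place}
\label{ss:complex}
Choose~$\tau_0$ in~$\HH$ with $j(\tau_0)=\sm_0$, and put
\[
\delta(\tau)\coloneqq\frac{|\tau-\tau_0|^2}{2\,\Im(\tau)\Im(\tau_0)}.
\]
The local degree of~$j$ at~$\tau_0$ is at most three.
So there are~$\kappa>0$ and $r_0$ in~$(0,1]$, computable from the Taylor expansion of~$j$ at~$\tau_0$, such that for $r\le r_0$ every~$\sm$ in~$\Lambda$ can be written as $j(\tau)$ with
\[
\delta(\tau)\le\kappa r^{2/3}\le1.
\]
Choose one such~$\tau$ for each~$\sm$.
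Since $D\ne D_0$, we have $\delta(\tau)>0$.
Let $(a,b,c)$ and $(a_0,b_0,c_0)$ be the forms with roots~$\tau$ and~$\tau_0$, and consider the integer matrices
\[
\phi\coloneqq\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix},
\qquad
\phi_0\coloneqq\begin{pmatrix}-b_0&-2c_0\\2a_0&b_0\end{pmatrix}.
\]
Their squares are~$D$ and~$D_0$, and~$\phi$ determines~$\sm$.
From $b=-2a\Re(\tau)$, $c=a|\tau|^2$, $|D|^{1/2}=2a\Im(\tau)$ and the same identities for~$\tau_0$, we get
\[
t(\phi)=2bb_0-4ac_0-4a_0c=-T(1+\delta(\tau)).
\]
In particular $T<|t(\phi)|\le2T$.
So~$\phi$ does not commute with~$\phi_0$, since otherwise $t(\phi)^2=T^2$.
As $t(\phi)^2-T^2$ is a positive integer,
\[
1\le t(\phi)^2-T^2\le3\kappa r^{2/3}T^2,
\]
and therefore $1\ll r^{1/3}T$.
The number of values of~$t(\phi)$ is thus at most $\kappa r^{2/3}T+1\ll r^{1/3}T$.
Lemma~\ref{l:quaternions}$(ii)$ with $R=M_2(\Z)$ gives $\#\Lambda\ll r^{1/3}T^{1+\varepsilon}$, which is more than required.
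\qed

\subsection{Congruent elliptic curves}
\label{ss:congruent}
Let~$v$ be a prime~$p$, and let~$\cO$ be the ring of integers of~$\Qalg_p$.
By a \emph{curve over~$\cO$} we mean the elliptic curve given by a Weierstrass equation with coefficients in~$\cO$ and unit discriminant.
We use the following standard facts.
The references that assume a discrete valuation apply because any finite collection of curves, points and homomorphisms is defined over a finite extension of~$\Q_p$.
\begin{enumerate}[label=(\alph*)]
\item A homomorphism between the generic fibers of two curves over~$\cO$ extends uniquely over~$\cO$ \cite[Section~1.2, Proposition~8]{BLR90}.
\item A homomorphism of elliptic curves over a local ring is zero or an isogeny \cite[Theorem~2.4.2]{KM85}.
So it is determined by its reduction to the residue field.
\item The endomorphism ring of an elliptic curve over~$\overline{\mathbb F}_p$ is an order in an imaginary quadratic field or in a definite quaternion algebra \cite[III.9.4 and~V.3.1]{Sil09}.
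\item If~$E$ is a curve over~$\cO$ and $n\ge2$, then the kernel of $E(\cO)\to E(\cO/p^n\cO)$ is torsion free.
Indeed, since $n>1/(p-1)$, the formal logarithm identifies this kernel with the additive group~$p^n\cO$ \cite[IV.6.4(b) and~VII.2.2]{Sil09}.
\end{enumerate}

\begin{lemma}
\label{l:models}
There is a curve~$E_0$ over~$\cO$ with $j$-invariant~$\sm_0$ and the following property.
If $n\ge1$ and~$z$ in~$\cO$ satisfies $|z-\sm_0|_p\le p^{-12n}$, then~$z$ is the $j$-invariant of a curve over~$\cO$ whose equation is congruent to that of~$E_0$ modulo~$p^n$.
\end{lemma}

\begin{proof}
Use the Legendre family if~$p$ is odd, and the Deuring family if $p=2$:
\begin{align*}
y^2&=x(x-1)(x-s), & c_4(s)&=16(s^2-s+1), & \Delta(s)&=16s^2(s-1)^2;\\
y^2+sxy+y&=x^3, & c_4(s)&=s(s^3-24), & \Delta(s)&=s^3-27.
\end{align*}
For~$z$ in~$\cO$, the polynomial $F_z\coloneqq c_4^3-z\Delta$ has degree~$6$ or~$12$ and unit leading coefficient, so its roots are in~$\cO$.
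Since~$c_4$ and~$\Delta$ have no common zero in the residue field, $\Delta(s)$ is a unit for each root~$s$.
Each root thus gives a curve over~$\cO$ with $j$-invariant~$z$.
Let~$E_0$ be given by a root~$s_0$ of~$F_{\sm_0}$.
The product of $|s-s_0|_p$ over the roots~$s$ of~$F_z$, with multiplicity, is $|F_z(s_0)|_p=|z-\sm_0|_p$.
If this is at most~$p^{-12n}$, then one of the factors is at most~$p^{-n}$.
\end{proof}

Fix this curve~$E_0$ and an integer $n\ge2$.
Call a curve over~$\cO$ \emph{congruent to~$E_0$} if its equation agrees with that of~$E_0$ modulo~$p^n$.
Let~$R_n$ and~$R$ be the endomorphism rings of the reductions of~$E_0$ to~$\cO/p^n\cO$ and to the residue field.
If~$E$ and~$E'$ are congruent to~$E_0$, then by~(a) and~(b) reduction gives injections
\[
\Hom(E,E')\hookrightarrow R_n\hookrightarrow R.
\]
They are compatible with composition, and we treat them as inclusions.

\begin{lemma}
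\label{l:saturation}
Let~$E$ and~$E'$ be congruent to~$E_0$.
\begin{enumerate}
\item If~$w$ is in~$R_n$ and~$Nw$ is in $\Hom(E,E')$ for some integer $N\ge1$, then~$w$ is in $\Hom(E,E')$.
\item If~$\phi$ is in~$\End(E)$ but not in~$\Z$, then~$\End(E)$ is the centralizer of~$\phi$ in~$R_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\colon E\to E'$ reduce to~$Nw$, and let~$P$ be an $N$-torsion point of $E(\Qalg_p)=E(\cO)$.
The torsion point~$u(P)$ reduces modulo~$p^n$ to $w(NP)=0$, so $u(P)=0$ by~(d).
Hence $u=Nu'$ for some~$u'$ in $\Hom(E,E')$ \cite[III.4.11]{Sil09}.
Since~$R$ is torsion free, $w=u'$.
This proves~$(i)$.

By~(c), the centralizer of~$\phi$ in $R\otimes\Q$ is $\Q(\phi)=\End(E)\otimes\Q$.
By~$(i)$ with $E'=E$, its intersection with~$R_n$ is~$\End(E)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:discs} at a prime}
\label{ss:padic}
Put $r_0\coloneqq p^{-24}$, and for $r\le r_0$ define $n\ge2$ by
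\[
p^{-12(n+1)}<r\le p^{-12n}.
\]
Fix square roots~$\sqrt D$ and~$\sqrt{D_0}$ in~$\cO$.
For each~$\sm$ in~$\Lambda$, use Lemma~\ref{l:models} to choose a curve~$E$ congruent to~$E_0$ with $j$-invariant~$\sm$.
Of the two square roots of~$D$ in~$\End(E)$, let~$\phi$ be the one that acts on the tangent space at the origin as~$\sqrt D$.
Define~$\phi_0$ in~$\End(E_0)$ in the same way, using~$\sqrt{D_0}$.
We view~$\phi$ and~$\phi_0$ in~$R_n$.

\smallskip\noindent\textbf{Step 1.} \emph{The elements~$\phi$ and~$\phi_0$ do not commute.}
If they did, then~$\phi_0$ would be in~$\End(E)$ by Lemma~\ref{l:saturation}$(ii)$.
By the same lemma, $\End(E)$ and~$\End(E_0)$ would both equal the centralizer of~$\phi_0$ in~$R_n$, contradicting $D\ne D_0$.
In particular, by~(c) the ring~$R$ is an order in a definite quaternion algebra.

\smallskip\noindent\textbf{Step 2.} \emph{The element~$\phi$ determines~$\sm$.}
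Suppose two of the chosen curves, $E$ and~$E'$, give the same~$\phi$.
They have complex multiplication by the same order, so there is a nonzero~$u$ in $\Hom(E,E')$.
The homomorphism $u\phi-\phi u$ from~$E$ to~$E'$ is zero on tangent spaces.
As the characteristic is zero, it vanishes.
So by Lemma~\ref{l:saturation}$(ii)$ the element~$u$ of~$R_n$ also lies in the quadratic order~$\End(E)$.
Let~$\bar u$ be its conjugate there.
Then the positive integer~$u\bar u$ lies in $\Hom(E,E')\cdot\End(E)=\Hom(E,E')$, and Lemma~\ref{l:saturation}$(i)$ shows that~$1$ is in $\Hom(E,E')$.
By symmetry, $1$ is also in $\Hom(E',E)$.
These two homomorphisms are inverse to each other, so~$E$ and~$E'$ have the same $j$-invariant.

\smallskip\noindent\textbf{Step 3.} \emph{The integer~$t(\phi)$ takes at most $3Tp^{-n/2}$ values.}
The action on the tangent space of~$E_0$ modulo~$p^n$ is a ring homomorphism $R_n\to\cO/p^n\cO$.
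It sends~$\phi$ to~$\sqrt D$ and~$\phi_0$ to~$\sqrt{D_0}$, so
\[
t(\phi)\equiv2\sqrt D\sqrt{D_0}\pmod{p^n\cO}.
\]
Hence the integers~$t(\phi)$ lie in a single class modulo~$p^n$, and~$p^n$ divides $T^2-t(\phi)^2$.
By Lemma~\ref{l:quaternions}$(i)$ we have $|t(\phi)|<T$.
It follows that $p^n\le T^2$, and that the number of values is at most $2Tp^{-n}+1\le3Tp^{-n/2}$.

\smallskip
The three steps and Lemma~\ref{l:quaternions}$(ii)$ give $\#\Lambda\ll p^{-n/2}T^{1+\varepsilon}$.
Since $p^{-n/2}<p^{1/2}r^{1/24}$, Theorem~\ref{t:discs} follows.
\qed

\section{Reduced forms and heights}
\label{s:height}

Here we prove Theorem~\ref{t:height}, after one lemma.
Implied constants in this section are absolute, and~$\ell$ denotes a prime.
Fix a discriminant~$D$.
For $a\ge1$, let~$\rho(a)$ be the number of forms $(a,b,c)$ of discriminant~$D$ with $-a<b\le a$.

\begin{lemma}
\label{l:rho}
The function~$\rho$ is multiplicative, and for $y\ge2$ we have
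\[
\sum_{\ell^k\le y}\rho(\ell^k)\log\ell^k\ll y.
\]
\end{lemma}

\begin{proof}
Writing $b=2x+D$, the equation $b^2-4ac=D$ becomes
\[
ac=F(x)\coloneqq x^2+Dx+(D^2-D)/4.
\]
So~$\rho(a)$ counts the classes~$x$ modulo~$a$ that satisfy the following condition for each prime power~$\ell^k$ exactly dividing~$a$: we have $\ell^k\mid F(x)$, and if $\ell\mid 2x+D$ then $\ell^{k+1}\nmid F(x)$.
In view of
\[
F(x)-F(x')=(x-x')(x+x'+D),
\]
this condition depends only on~$x$ modulo~$\ell^k$.
Thus~$\rho$ is multiplicative, by the Chinese remainder theorem.
The same identity shows that if~$\ell^k$ divides~$F(x)$ and~$F(x')$, then~$x'$ is congruent to~$x$ or to~$-x-D$ modulo~$\ell^{\lceil k/2\rceil}$.
Hence $\rho(\ell^k)\le2\ell^{\lfloor k/2\rfloor}$.

By Chebyshev's estimate there are $O(y/\log y)$ primes up to~$y$, so the terms with $k=1$ contribute~$O(y)$.
The terms with $k\ge2$ involve $O(y^{1/2}/\log y)$ primes.
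Summing a geometric series, each of these primes contributes $O(y^{1/2}\log y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:height}]
Put $A\coloneqq|D|^{1/2}$.
Let~$\cR$ be the set of \emph{reduced} forms of discriminant~$D$: those with $-a<b\le a\le c$, and with $b\ge0$ if $a=c$.
They satisfy $a\le A/\sqrt3$, and $(a,b,c)\mapsto j\bigl(\frac{-b+iA}{2a}\bigr)$ is a bijection from~$\cR$ to~$\Lambda_D$.
Since $j(\tau)=e^{-2\pi i\tau}+O(1)$ for $\Im(\tau)\ge\sqrt3/2$, the terms of~\eqref{eq:height} with $v=\infty$ give
\[
\Sigma\coloneqq\sum_{(a,b,c)\in\cR}\frac Aa\ll h(D)(H_D+1).
\]
The reduced form with $a=1$ shows that $A\le\Sigma$.
It remains to prove that $h(D)\log A\ll\Sigma$.

Write~$\log a$ as the sum of~$\log\ell^k$ over the prime powers exactly dividing~$a$, and put $a=m\ell^k$.
Lemma~\ref{l:rho} gives
\[
\sum_{a\le A}\rho(a)\log a
\le\sum_{m\le A/2}\rho(m)\sum_{\ell^k\le A/m}\rho(\ell^k)\log\ell^k
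\ll\sum_{m\le A/2}\rho(m)\frac Am.
\]
If $m\le A/2$, then every form $(m,b,c)$ counted by~$\rho(m)$ is reduced, because $4mc=b^2+A^2\ge b^2+4m^2$.
So the last sum is at most~$\Sigma$.
Finally, $\log A\le\log a+A/a$ for every~$a$, and summing over~$\cR$ we obtain
\[
h(D)\log A\le\sum_{a\le A}\rho(a)\log a+\Sigma\ll\Sigma.
\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem and of Theorem~\ref{t:genus0}}
\label{s:main}

Both results follow from the next proposition.
Note that $H_D\to\infty$ as $|D|\to\infty$, by Theorem~\ref{t:height}.
For~$v$ in~$M_\Q$ and a singular modulus~$z$ outside~$\Lambda_D$, put
\[
\mu_v(D,z)\coloneqq\frac1{h(D)}\sum_{\sm\in\Lambda_D}\log^+\frac1{|\sm-z|_v}.
\]

\begin{proposition}
\label{p:proximity}
For fixed~$v$ and~$z$, we have $\mu_v(D,z)=o(H_D)$ as $|D|\to\infty$, with an effective rate.
\end{proposition}

\begin{proof}
Given $\varepsilon>0$, let~$C$ and~$r_0$ be as in Theorem~\ref{t:discs} with $\sm_0=z$, and put $U\coloneqq48\varepsilon\log|D|$.
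Suppose~$|D|$ is so large that~$z$ is outside~$\Lambda_D$, that $e^{-U}\le r_0$ and that $C|D|^{-\varepsilon}\le2\varepsilon$.
Use the trivial bound~$h(D)$ for $s\le U$, and Theorem~\ref{t:discs} for $s>U$, to get
\begin{align*}
\mu_v(D,z)
&=\frac1{h(D)}\int_0^\infty\#\{\sm\in\Lambda_D : |\sm-z|_v\le e^{-s}\}\,ds\\
&\le U+24Ce^{-U/24}\,\frac{|D|^{1/2+\varepsilon}}{h(D)}
\le48\varepsilon\left(\log|D|+\frac{|D|^{1/2}}{h(D)}\right).
\end{align*}
By Theorem~\ref{t:height} this is at most $48\varepsilon C'(H_D+1)$, and~$C'$ does not depend on~$\varepsilon$.
\end{proof}

\subsection{Proof of the Main Theorem}
\label{ss:main}
Let~$D_0$ be the discriminant of~$\sm_0$.
Suppose that~$\sm$ is in~$\Lambda_D$ with $D\ne D_0$, and that $\sm-\sm_0$ is an $S$-unit.
Apply~\eqref{eq:height} to $1/(\sm-\sm_0)$, in a Galois extension containing~$\sm$ and~$\sm_0$.
Only the places in $S\cup\{\infty\}$ contribute.
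As~$\sigma$ varies, $\sigma(\sm)$ takes each value in~$\Lambda_D$ equally often, while $\sigma(\sm_0)$ stays in~$\Lambda_{D_0}$.
Therefore
\[
H_D-H_{D_0}-\log2
\le\nh(\sm-\sm_0)
=\nh\left(\frac1{\sm-\sm_0}\right)
\le\sum_{v\in S\cup\{\infty\}}\ \sum_{z\in\Lambda_{D_0}}\mu_v(D,z).
\]
By Proposition~\ref{p:proximity}, the right side is at most~$H_D/2$ once~$|D|$ exceeds an effective bound depending on~$\sm_0$ and~$S$.
In that case $H_D\le2H_{D_0}+2\log2$, and Theorem~\ref{t:height} bounds~$|D|$ effectively.
Since each~$\Lambda_D$ is finite, the Main Theorem is proved.
\qed

\subsection{Proof of Theorem~\ref{t:genus0}}
Put $X\coloneqq X(\Gamma\cap\SL(2,\Z))$.
The map $j\colon X\to\PP^1$ is unramified outside the fibers over~$0$, $1728$ and~$\infty$, so the pair $(X,j)$ has a model over~$\Qalg$ \cite[Section~4.6]{Sza09}.
The function~$f$ is in~$\Qalg(X)$, because this field is algebraically closed in~$\C(X)$.

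Write $\fsm_0=f(\tau_0)$ with~$\tau_0$ imaginary quadratic.
As~$X(\Gamma)$ has genus zero, it carries a function with divisor $[\tau_0]-[i\infty]$.
Let~$g$ be its pullback to~$X$.
The poles of~$g$ are cusps, and its zeros are the images of the points~$\gamma(\tau_0)$ with~$\gamma$ in~$\Gamma$.
Each~$\gamma$ preserves the set of cusps of~$\Gamma$, which is~$\PP^1(\Q)$ \cite[Proposition~1.30]{Shi71}.
So~$\gamma$ acts as a M\"obius map with rational coefficients, and~$\gamma(\tau_0)$ is imaginary quadratic.
Hence there is a finite Galois stable set~$Z$ of singular moduli that contains the values of~$j$ at the zeros of~$g$.
In particular the divisor of~$g$ is defined over~$\Qalg$, and after scaling we may assume that~$g$ is in~$\Qalg(X)$.

Put $J\coloneqq\prod_{z\in Z}(j-z)$.
Every pole of~$1/g$ is a pole of $1/(f-\fsm_0)$ and of~$1/J$.
Thus~$1/g$ satisfies a monic equation over $\Qalg[1/(f-\fsm_0)]$, and another over $\Qalg[1/J]$.
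Enlarge~$S$ so that the constants in the first equation are $S$-integers.

Now let~$\tau$ be such that~$j(\tau)$ is in~$\Lambda_D$ but not in~$Z$, and such that $f(\tau)-\fsm_0$ is an $S$-unit.
Below, implied constants are independent of~$\tau$.
The first equation shows that~$1/g(\tau)$ is an $S$-integer.
The second shows that for all~$\sigma$ in $\Gal(\Qalg|\Q)$ and~$v$ in $S\cup\{\infty\}$,
\[
\log^+\frac1{|\sigma(g(\tau))|_v}\ll1+\sum_{z\in Z}\log^+\frac1{|\sigma(j(\tau))-z|_v}.
\]
By~\eqref{eq:height} and Proposition~\ref{p:proximity}, it follows that
\[
\nh(g(\tau))=\nh(1/g(\tau))\ll1+\sum_{v\in S\cup\{\infty\}}\ \sum_{z\in Z}\mu_v(D,z)=o(H_D).
\]
On the other hand, let~$\Phi$ be an irreducible polynomial over~$\Qalg$ with $\Phi(j,g)=0$.
The polynomial $\Phi(\,\cdot\,,g(\tau))$ is nonzero, since~$g$ is nonconstant, and it has~$j(\tau)$ as a root.
Bounding the height of a root by that of the coefficients \cite[VIII.5.9]{Sil09} gives $H_D\ll1+\nh(g(\tau))$.
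So~$|D|$ is bounded.
This leaves finitely many possibilities for the image of~$\tau$ in~$X$, and hence for~$f(\tau)$.
\qed

\end{document}
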